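\documentclass[12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\n}{\mathbf n}
\newcommand{\E}{\mathbb E}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\pf}{\noindent\textbf{Proof:\ }}
\newcommand{\epf}{\hfill$\Box$\medskip}

\begin{document}
\title[Optimal lattices for the large sieve]{Optimal lattices for the large
sieve and for the lower frame bound of Gaussian Gabor systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the lattices of given density on which the Gaussian short-time Fourier
transform has the smallest large sieve constant, and those on which it has the
largest lower frame bound. The hexagonal lattice is the unique solution of the
first problem at every density, and of the second at every density larger than
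one. This proves the strong form of the Strohmer-Beaver conjecture, known so
far for even integer densities. The recent theorem on the optimal condition
number is a consequence. The proof rests on a shearing principle, which
improves each of the two constants separately and is obtained by gauge
transformations of a band matrix.
\end{abstract}
\maketitle

\section{Introduction}

A large sieve inequality bounds the energy that a function can place on a
sparse set. Donoho and Logan \cite{DL} used such inequalities to recover
band-limited signals, and Abreu and Speckbacher \cite{AS} brought them to the
short-time Fourier transform
\[
V_\varphi f(x,\xi)=\int_\R f(t)\varphi(t-x)e^{-2\pi i\xi t}dt,\qquad
\varphi(t)=2^{1/4}e^{-\pi t^2}.
\]
In the time-frequency plane the constants depend on the shape of the set, and
one wants to know the extremal shapes. For sets of given area it was
conjectured in \cite{AS} that discs are extremal, and Nicola and Tilli
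\cite{NT} proved this.

Here we treat the corresponding question for lattices $\Lambda\subset\R^2$ of
given density $\delta$. Let $A_\Lambda$ and $B_\Lambda$ be the best constants in
\begin{equation}\label{frame}
A_\Lambda\|f\|_2^2\le\sum_{\lambda\in\Lambda}|V_\varphi f(\lambda)|^2\le
B_\Lambda\|f\|_2^2,\qquad f\in L^2(\R).
\end{equation}
They are also the best constants for sampling the Bargmann-Fock space on
$\Lambda$. The number $B_\Lambda$ is the large sieve constant of $\Lambda$. The
lower frame bound $A_\Lambda$ is positive exactly when $\delta>1$ \cite{Ly,SW}.
It controls the amplification of noise in reconstruction, and for $p=2$ it is
the denominator in the discrete concentration estimate of
\cite[Section 6.1]{AS}.

Strohmer and Beaver \cite{SB} conjectured that the hexagonal lattice minimizes
$B_\Lambda/A_\Lambda$; see also \cite{AD}. This was proved very recently in
\cite{OLS}, by comparing the quotients directly. The strong form of the
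conjecture, stated by Faulhuber \cite[Conjecture III.2]{F2}, says that the
hexagonal lattice optimizes \emph{each} constant. For even integer $\delta$ the
constants are extreme values of theta functions. In that case the statement on
$B_\Lambda$ was deduced in \cite{F1} from Montgomery's theorem \cite{M}, and the
statement on $A_\Lambda$ was proved by B\'etermin, Faulhuber and Steinerberger
\cite{BFS}. Rectangular lattices of integer density are treated in \cite{FS},
and estimates near the critical density are given in \cite{BGL,LW}. We know of
no earlier proof of either statement for all densities.

\medskip
\noindent\textbf{Theorem.} \emph{Let $\Lambda$ be a lattice of density $\delta$
and let $\Lambda_h$ be a hexagonal lattice of the same density. Then
\[
B_\Lambda\ge B_{\Lambda_h}\quad(\delta>0),\qquad
A_\Lambda\le A_{\Lambda_h}\quad(\delta>1).
\]
In each case equality holds only if $\Lambda$ is a rotation of $\Lambda_h$. For
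$\delta<1$, the lattice $\Lambda_h$ is also the unique maximizer of the lower
Riesz bound of the Gaussian Gabor system.}
\medskip

For non-integer $\delta$ the two constants are spectral edges of a
noncommutative operator, and no formula for them is available. We do not
compute them. We show that they improve when the rows of the lattice slide
until each point lies above the midpoint of two points in the next row. This
shear is the first step in Montgomery's argument for theta functions. Applied
to a suitable row it forces an optimal lattice to be hexagonal, much as
Steiner symmetrization forces an optimal set to be a disc. To compare spectra
along the shear, we multiply an extremal vector by a carefully chosen phase.

The argument ends in explicit inequalities between elementary and Bessel
functions. We reduce these to functions of one variable and record the values
needed to check them. Decimal bounds are rounded in the safe direction.

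Section 2 sets up the operator and the trial vectors. Section 3 states the
shearing principle and deduces the Theorem. Section 4 proves the principle away
from the critical density, and Section 5 proves it near that density. Section 6
lists open problems.

\section{Preliminaries}

\subsection{The frame operator}
Rotations and reflections do not change the constants in \eqref{frame}, so we
take $\Lambda=(\delta y)^{-1/2}(\Z+\tau\Z)$ with $\tau=x+iy$. The hexagonal
lattice corresponds to $\tau_0=e^{i\pi/3}$. For $\n=(l,k)\in\Z^2$ put
\[
a_\n=\frac{\pi|l+k\tau|^2}{2y},\qquad
W_\n f(m)=e^{2\pi i(l+kx)(m+k\delta/2)}f(m+k\delta).
\]
By Janssen's representation \cite{J}, the frame operator is unitarily
equivalent to $\delta H_\tau$, where
\[
H_\tau=\sum_\n e^{-\delta a_\n}W_\n\quad\text{on }L^2(\R),\qquad
W_\n W_{\n'}=e^{i\pi\delta(kl'-lk')}W_{\n+\n'}.
\]
Let $A(\tau)$ and $B(\tau)$ be the bottom and the top of the spectrum of
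$H_\tau$.

An absolutely convergent series of time-frequency shifts along a lattice has
the same spectrum as the associated twisted convolution on $\ell^2(\Z^2)$
\cite{R,GL}. Hence the spectrum depends only on the coefficients and on the
multiplication rule. In particular $A$ and $B$ are continuous in $\tau$. They
are also continuous in $\delta$ \cite{GRS}. The Gram matrix of the Gabor system
of density $1/\delta$ is the twisted convolution associated with $H_\tau$, so
the assertions for densities below one follow from those for densities above
one. From now on
\[
\delta=1+\theta\ge1 .
\]

\subsection{Band structure}
We fix the notation
\begin{gather*}
\beta=\frac{\pi y}{\delta},\quad P=e^{-2\beta},\quad p=e^{-\pi\delta/(2y)},\quad
b=e^{-\pi\delta y/2},\quad c=bp^{1/4},\quad \varrho=\frac pc,\\
r=\frac{b^4}{P}=e^{-2\pi y(\delta-1/\delta)},\quad \alpha=\pi(1-2x),\quad
w(u)=\sqrt{2\beta/\pi}\,e^{-2\beta u^2},
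\end{gather*}
and write $\|u\|$ for the distance from $u\in\R$ to $\Z$. Poisson summation in
$l$ gives
\begin{equation}\label{band}
\langle H_\tau f,f\rangle=\sum_{k\in\Z}b^{k^2}\int\sum_{j\in\Z}(-1)^{jk}
e^{-i\alpha jk}w(j-m)\,f\big(m+\tfrac{k\delta}2\big)
\overline{f\big(m-\tfrac{k\delta}2\big)}\,dm .
\end{equation}
For $x=1/2$ we write $H$ for $H_\tau$. Its bands are the real functions
\[
h_k(m)=b^{k^2}\sum_j(-1)^{jk}w(j-m)=b^{k^2}\sum_lp^{(l+k/2)^2}\cos\pi(2l+k)m .
\]
The diagonal $h=h_0$ does not depend on $x$, and $|h_k|\le b^{k^2}h$. Its extreme
values are $h_+=h(0)$ and $h_-=h(1/2)$. Test functions with small support give
\begin{equation}\label{triv}
A(\tau)\le h_-,\qquad B(\tau)\ge h_+ .
\end{equation}
The operator $H_\tau$ is a direct integral of matrices on
$\ell^2(\xi+\delta\Z)$ that depend strongly continuously on $\xi$. Formula
\eqref{band} holds on each fibre, with sums in place of integrals.

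\subsection{Trial vectors}
Let $\epsilon_\n=(-1)^{l+k+lk}$, $V_\n=\epsilon_\n W_\n$ and
$\Theta(s;\tau)=\sum_\n\epsilon_\n e^{-sa_\n}$. By Poisson summation,
\begin{equation}\label{Theta}
\Theta(s;\tau)=\sqrt{2y/s}\sum_{k+n\ \mathrm{odd}}(-1)^k
e^{-\pi y(sk^2+n^2/s)/2}\cos\pi knx .
\end{equation}
Exchanging $k$ and $n$ shows that $\Theta(1;\tau)=0$.

\begin{lemma}\label{L1}
If $\theta>0$, then $A(\tau)\le\Theta(1+2\theta;\tau)$. If
$e_\n=e^{-\delta a_\n}\le1/4$ for all $\n\ne0$, then every state $\omega$
satisfies
\[
\omega(H_\tau)\ge\Theta(\delta;\tau)+\sum_{\n\ \mathrm{primitive}}
e_\n(1-4.1e_\n^3)\big(1-\Re\omega(V_\n)\big).
\]
\end{lemma}

\pf The $V_\n$ obey the multiplication rule of the $W_\n$ with $\theta$ in place
of $\delta$. Realize them as time-frequency shifts along
$\sqrt{\theta/y}\,(\Z+\tau\Z)$ and test with $\varphi$. This gives the first
claim. For the second, note that $\epsilon_\n=1$ only on $2\Z^2$, and use
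\begin{equation}\label{power}
1-\Re\omega(V^j)\le j^2\big(1-\Re\omega(V)\big),\qquad V\text{ unitary},
\end{equation}
on the even multiples of each primitive vector. \epf

\begin{lemma}\label{L2}
Let $x=1/2$ and $0.6\le y\le1$. Put either $d=h_--A(\tau)$ and
$\sigma=|\cos\frac{\pi\delta}2|$, or $d=B(\tau)-h_+$ and
$\sigma=|\sin\frac{\pi\delta}2|$. Then, for every $z\ge0$,
\[
d\ge4cJ_1(z)-2p\big(1-J_0(2\sigma z)\big)-6.1cp^2z-8.1p^4\sigma^2z^2-2.4c^4 .
\]
\end{lemma}

\pf In the first case take $\xi=1/2$ and $\phi=\pi\delta$. In the second take
$\xi=0$ and $\phi=\pi\theta$. By continuity in $\delta$ we may assume
$\sin(\phi/2)\ne0$. Test on the fibre with $\psi_n=\pm J_n(\gamma)$, where
$2\gamma|\sin(\phi/2)|=z$.

On the bond $(n,n+1)$, the leading term $2c\cos\pi m$ of $h_1$ equals
$2c\sin((n+\frac12)\phi)$, up to a sign that is constant or alternating.
Choose the signs of $\psi$ to absorb this sign in the favourable way. Graf's
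formula \cite[\S11.3]{W},
\[
\sum_nJ_n(\gamma)J_{n+k}(\gamma)e^{i(n+k/2)t}=i^kJ_k\big(2\gamma\sin\tfrac t2\big),
\]
then evaluates every Fourier mode of every band. The leading modes of $h_1$ and
$h$ give the first two terms. Their higher modes give the next two, because
$|J_1(u)|\le|u|/2$ and $1-J_0(u)\le u^2/4$. The constant mode of $h_2$
contributes $0$. Its other modes contribute at most $2b^4p=2c^4$, as
$|J_2|<0.49$. The remaining bands contribute at most $3b^9\le0.4c^4$. \epf

\section{A shearing principle}

The Theorem follows from two propositions. In both, $0\le x\le1/2$.

\begin{proposition}\label{shear}
Let $x<1/2$.
\begin{enumerate}
\item[(a)] If $\delta>1$ and $0.6\le y\le1$, then $A(x+iy)<A(\frac12+iy)$.
\item[(b)] If $\delta\ge1$ and $0.657\le y\le1$, then $B(x+iy)>B(\frac12+iy)$.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{long}
If $\delta>1$ and $y\ge3/2$, then $A(\tau)<A(\tau_0)$. If $\delta\ge1$ and
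$y\ge4/3$, then $B(\tau)>B(\tau_0)$.
\end{proposition}

\subsection{Proof of the Theorem}
Every lattice shape has a representative with $0\le x\le1/2$ and $|\tau|\ge1$.
By Proposition \ref{long} and continuity, $A$ attains its maximum on this set,
and every maximizer $\tau$ has $y<3/2$. The point $\tau'=\tau/|\tau|^2$
represents the same shape, and
\[
0\le\Re\tau'\le\tfrac12,\qquad
1\ge\operatorname{Im}\tau'\ge\frac{y}{y^2+1/4}\ge\frac35 .
\]
Proposition \ref{shear} forces $\Re\tau'=1/2$, that is, $|\tau|^2=2x$. Since
$|\tau|^2\ge1\ge2x$, we get $\tau=\tau_0$. The same argument applies to a
minimizer of $B$. There $y<4/3$, so $\operatorname{Im}\tau'\ge48/73>0.657$.
\epf

\subsection{Elongated lattices}
We prove Proposition \ref{long}. Let $\kappa=\pi\delta/\sqrt3$. Each spectral
edge of $H_{\tau_0}$ is attained by a state $\omega$, which we may average over
the rotations of the lattice. Then $\omega(W_\n)$ has one real value $a$ on the
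six shortest vectors, and
\begin{equation}\label{hex}
|\omega(H_{\tau_0})-1-6ae^{-\kappa}|\le7e^{-3\kappa}.
\end{equation}
Let $U_1,U_2,U_3$ be the shifts by three shortest vectors with sum zero. Then
$[U_1,U_2]=\pm2i\sin(\pi\delta)U_3^*$ and $U_1U_2U_3=e^{\pm i\pi\delta}$. Apply
the Cauchy-Schwarz inequality to $\omega([U_1-a,U_2-a])$, as in Robertson's
uncertainty relation, and use that $U\mapsto\arccos\Re\omega(U)$ is subadditive.
We obtain
\begin{equation}\label{abound}
|a\sin\pi\delta|\le1-a^2,\qquad
a\le\cos\tfrac{\pi(2-\delta)}3\quad(1\le\delta\le2).
\end{equation}
In particular $|a|\le2^{-1/2}$ for $5/4\le\delta\le7/4$.

\emph{The upper bound.} We have $B(\tau)\ge1+2e^{-3\pi\delta/8}$ by
\eqref{triv}. So it suffices that $2e^{0.6357\delta}>6a+7e^{-2\kappa}$. For
$\delta\ge7/4$ this reads $6.08>6.02$, and on $[5/4,7/4]$ it reads $4.42>4.32$.
For $\delta=5/4-u$ with $0\le u\le1/4$, tangent and chord estimates show that the
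left side is at least $4.42-2.82u$ and the right side is at most $4.32-3.99u$.

\emph{The lower bound.} For $\delta\ge5/4$ we use
$A(\tau)\le1-2e^{-\pi\delta/3}(1-e^{-\pi\delta})$. By \eqref{hex} we need
$2e^{0.766\delta}(1-e^{-\pi\delta})>6|a|+7e^{-2\kappa}$. This reads $5.1>4.32$ on
$[5/4,7/4]$, and $7.6>6.02$ beyond.

Now let $0<\theta\le1/4$ and $s=1+2\theta$. The terms of the sum in
\eqref{Theta} with $k^2+n^2\ge5$ cancel at $s=1$. Estimating their derivative in
$s$ shows that they contribute less than $0.01\theta$ to $\Theta(s;\tau)$ when
$y\ge3/2$. The other terms give $2\sqrt{2y/s}\,(e^{-\pi y/(2s)}-e^{-\pi sy/2})$,
whose logarithmic derivative in $y$ is at most $\frac3{2y}-\frac\pi{2s}<0$.
Lemma \ref{L1} and \eqref{abound} therefore give
\begin{align*}
A(\tau)&\le\mathcal U(\theta):=2\sqrt{3/s}\,\big(e^{-3\pi/(4s)}-e^{-3\pi s/4}\big)
+0.01\theta,\\
A(\tau_0)&\ge\mathcal L(\theta):=\Theta(\delta;\tau_0)+6e^{-\kappa}
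(1-4.1e^{-3\kappa})\Big(1+\tfrac12\sin\pi\theta-
\sqrt{1+\tfrac14\sin^2\pi\theta}\Big).
\end{align*}
Both functions are concave on $[0,1/4]$ and vanish at $0$, so their quotients by
$\theta$ decrease. The following values show that $\mathcal U<\mathcal L$.
\[
\begin{array}{c|ccccc}
\theta\in&(0,.05]&[.05,.1]&[.1,.15]&[.15,.2]&[.2,.25]\\ \hline
\mathcal U/\theta\le&3.106&2.822&2.580&2.372&2.192\\
\mathcal L/\theta\ge&3.118&2.860&2.623&2.407&2.213
\end{array}
\]
\epf

\section{Gauge transformations and explicit estimates}

The rest of the paper proves Proposition \ref{shear}. Fix $0<\alpha\le\pi$ and
$0.6\le y\le1$. Let $f$ be a real unit vector, let $\lambda=\langle Hf,f\rangle$,
and put $F_k(m)=f(m+k\delta/2)f(m-k\delta/2)$. We let $\lambda$ tend to the
spectral edge under consideration. All final inequalities are strict and
uniform in $f$, so we omit the errors that vanish in this limit.

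Given a real measurable function $G$, choose a unimodular $U$ with
$U(m+\delta/2)=e^{i\alpha G(m)}U(m-\delta/2)$. Let $G_k(m)$ be the mean of $G$
over the $k$ points $m+\delta(n-\frac{k+1}2)$, $1\le n\le k$. By \eqref{band},
\begin{equation}\label{Delta}
\begin{gathered}
\Delta:=\langle H_\tau Uf,Uf\rangle-\lambda=-2\sum_{k\ge1}\int D_kF_k,\\
D_k(m)=b^{k^2}\sum_j(-1)^{jk}w(j-m)\big(1-\cos\alpha k(j-G_k(m))\big).
\end{gathered}
\end{equation}
We must make $\Delta$ negative at the bottom of the spectrum and positive at
the top.

\subsection{A gauge that rescales the first band}
The first band can be multiplied by a constant larger than one. The identity
behind this is a form of Landen's transformation.

\begin{lemma}\label{gauge}
There are an odd increasing function $G$ with $G(m+1)=G(m)+1$ and a constant
$\chi>0$ such that $D_1=-\chi h_1$. Moreover,
\[
\iota:=\frac{1-\cos\alpha}\chi\le\frac{(1-P)^2}{2P},\quad
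G'\le L:=1+\frac{4p}{1-p},\quad |G(m)-m|\le-\frac2\pi\log(1-p).
\]
\end{lemma}

\pf Put
\begin{gather*}
Z_\pm=\sum_j(\pm1)^je^{-\beta(j-m)^2-i\alpha j/2},\qquad
T(\alpha)=\sum_l(-1)^lP^{l^2}e^{il\alpha},\\
Z(\alpha)=\sum_j(-1)^je^{-2\beta(j-m)^2-i\alpha j}.
\end{gather*}
In the double sums for $Z_+Z_-$ and $\Re(Z_-\overline{Z_+})$, the terms whose two
indices have different parity cancel. What remains is
\[
Z_+Z_-=Z(\alpha)T(0),\qquad \Re(Z_-\overline{Z_+})=Z(0)T(\alpha).
\]
Define $G$ by $\alpha G=-2\arg Z_+$ and $G(0)=0$. Then
$\Re(Z(\alpha)e^{i\alpha G})=(1+\chi)Z(0)$, which is the first claim. By the
triple product,
\[
1+\chi=\frac{T(\alpha)}{T(0)}=\prod_{l\ge1}\Big(1+
\frac{2P^{2l-1}(1-\cos\alpha)}{(1-P^{2l-1})^2}\Big).
\]
The triple product for $Z_+$ gives
\[
G'(m)=\frac{2\beta\sin(\alpha/2)}\alpha\sum_{l\in\Z}
\frac1{\cosh2\beta(m-l-\frac12)+\cos(\alpha/2)}>0 .
\]
This function has mean $1$. Its $n$th Fourier coefficient has modulus
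$\frac{2\pi}\alpha\sinh\frac{\pi n\alpha}{2\beta}\big/\sinh\frac{\pi^2n}\beta
\le2p^{|n|}$, which gives the last two bounds. \epf

With this gauge, \eqref{Delta} becomes
\begin{equation}\label{Delta2}
\frac\Delta\chi=\lambda-\int hf^2-2\sum_{k\ge2}\int R_kF_k,\qquad
R_k=h_k+\frac{D_k}\chi .
\end{equation}
The function $u\mapsto1-\cos\min(\sqrt u,\pi)$ is concave and nondecreasing. By
Jensen's inequality, every real random variable $X$ satisfies
\begin{equation}\label{jensen}
\E(1-\cos\alpha X)\le\max(1,\E X^2)\,(1-\cos\alpha).
\end{equation}

\subsection{Densities away from the critical one}
We prove part (a) for $\delta\ge5/4$ and part (b) for $\delta\ge1.3$.

Give $j\in\Z$ the probability $w(j-m)/h(m)$. Then
$\E(j-m)^2=\frac1{4\beta}+\frac{h''}{16\beta^2h}$. Put $t=\delta/(2y)\ge5/8$, so
that $p=e^{-\pi t}$ and $P=e^{-\pi/t}$. By Lemma \ref{gauge} and Minkowski's
inequality, $\E(j-G_k)^2\le S^2$, where
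\[
S=\Big(\frac t{2\pi}+\frac{2t^2}{h_-}\sum_{l\ge1}l^2p^{l^2}\Big)^{1/2}
-\frac2\pi\log(1-p).
\]
Let $M=\max(1,4S^2)$ and $K=h_+\big(2P+(1-P)^2M\big)$. This is a function of $t$
alone, and
\begin{equation}\label{K}
K\le1.1+5.3p\quad(t\le1.4),\qquad K\le2.1\quad(\text{all }t).
\end{equation}
For the first bound, the values of $K$ at $t=.625,\ .7,\ .8,\ 1,\ 1.25,\ 1.4$ are
at most $1.837,\ 1.62,\ 1.43,\ 1.22,\ 1.14,\ 1.14$. For $t\ge1.4$ use
$h_+\le1.025$, $M\le1/\beta+1/4$ and $1-P\le2\beta/(1+\beta)$. By \eqref{jensen},
\[
2\sup|R_2|\le Kr,\qquad 2\sum_{k\ge3}\sup|R_k|\le2.26\,b^5Kr\le7.6c^4 .
\]

Take $d$ from Lemma \ref{L2} and set $g=(d-7.6c^4)/c$. Then
\[
|\lambda-h(m)|-7.6c^4\ge D(m):=cg+3.95p\sin^2\pi(m-\xi),
\]
with $\xi=1/2$ at the bottom and $\xi=0$ at the top. Write $D(m)/c$ as the
squared modulus of
$\sqrt g\cos\pi(m-\xi)+i\sqrt{g+3.95\varrho}\,\sin\pi(m-\xi)$. This shows that
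\[
\sqrt{D(m-\delta)D(m+\delta)}\ge D_*:=c\max\big(g,\ \tilde g\,|\sin2\pi\delta|\big),
\qquad \tilde g=\sqrt{g(g+3.95\varrho)} .
\]
Hence $\int|F_2|\le D_*^{-1}\int Df^2$. By \eqref{Delta2}, $\Delta$ has the
required sign as soon as $Kr<D_*$. We check this in three ranges, using
\[
\frac rc=\exp\Big(-\pi\Big(\frac{3\delta y}2-\frac{2y}\delta-\frac\delta{8y}\Big)\Big),
\qquad \varrho=\exp\Big(\pi\delta\Big(\frac y2-\frac3{8y}\Big)\Big).
\]
For $\delta\ge1.3$ we have $p\le0.13$, $c^3\le0.002$ and $pc^2\le0.00085$. Take
$z=1/(2.14\sigma^2\varrho+0.52)$ in Lemma \ref{L2} and use
$J_1(z)\ge z/2-z^3/16$. This gives
\begin{equation}\label{harm}
1/g\le0.57+2.33\sigma^2\varrho .
\end{equation}

\emph{The range $\delta\le1.42$.} The quotient $(1.1+5.3p)r/(c|\sin2\pi\delta|)$
is convex in $\delta$, so it suffices to bound it at the endpoints. There we
split at $y=0.7$ and maximize its two terms separately. The results are in the
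last column below. The first two bounds for $g$ come from $z=1$, and the third
is \eqref{harm}. The first row is needed only for part (a).
\[
\begin{array}{cc|cccc}
\delta&y&\sigma^2\le&g\ge&\tilde g\ge&\text{quotient}\le\\ \hline
{[1.25,1.3]}&[.6,1]&.207&1.61-.42\varrho&1.95&1.84\\
{[1.3,1.42]}&[.6,.7]&.8&1.72-1.31\varrho&1.80&1.70\\
{[1.3,1.42]}&[.7,1]&.8&1/(.57+1.864\varrho)&1.32&1.31
\end{array}
\]

\emph{The range $1.42\le\delta\le1.58$.} Here $\sigma^2\le0.625$, and
\[
\frac{Kr}{cg}\le(0.57+1.457\varrho)(1.1+5.3p)\frac rc .
\]
After expansion, each term decreases in $\delta$. At $\delta=1.42$ the right side
is below $0.95$ for $0.6\le y\le1$; its largest value is at $y=1$.

\emph{The range $\delta\ge1.58$.} Here $r/c\le0.351$ and $\varrho r/c\le0.108$.
By \eqref{K} and \eqref{harm}, $Kr/(cg)<0.95$. \epf

\section{Near the critical density}

\subsection{The lower bound}
Let $0<\theta\le1/4$, so that $\beta\ge1.507$ and $P\le0.0491$. As $\theta\to0$,
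both $A$ and its variation along the shear tend to zero, so every error has to
be $O(\theta)$. We keep the gauge of Lemma \ref{gauge} and write
$\Theta(s)=\Theta(s;\frac12+iy)$. By \eqref{Delta2} and Lemma \ref{L1}, it is
enough to prove
\begin{equation}\label{goal}
\Gamma:=\int hf^2+2\sum_{k\ge2}\int R_kF_k>\Theta(1+2\theta).
\end{equation}
For odd $k$ put $m_k=0$ and $s_k=-1$. For even $k$ put $m_k=1/2$ and
$s_k=(-1)^{k/2}$.

\medskip\emph{Step 1: an exact cancellation.} Each $G_k$ is increasing and fixes
$\frac12\Z$. Since $b^{k^2}=(rP)^{k^2/4}$, Poisson summation in $l$ turns the
identity $\Theta(1;x+i\beta/\pi)=0$ into
\[
h_-+2\sum_{k\ge1}s_kr^{-k^2/4}(h_k-D_k)(m_k)=0 .
\]
Subtract $1+\chi$ times the same identity for $x=1/2$. The terms with $k=1$
cancel, and
\begin{equation}\label{cancel}
h_-+2\sum_{k\ge2}s_kr^{-k^2/4}R_k(m_k)=0 .
\end{equation}

\emph{Step 2: localization of $f$.} Let
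\[
b_0=1+\int f^2\cos2\pi m,\qquad b_1=1+\int F_1\cos\pi m,
\]
and put $p'=p(1-4.1p^3)$ and $c'=c(1-4.1c^3)$. Both parts of Lemma \ref{L1} give
\begin{equation}\label{apriori}
2p'b_0+4c'b_1\le\Theta(1+2\theta)-\Theta(1+\theta)\le
\theta\sum_{\epsilon_\n=-1}a_\n e^{-\delta a_\n}\le7.3(p'+c')\theta .
\end{equation}
For the last inequality, the six shortest vectors contribute
$\frac\pi yp+2\pi(y+\frac1{4y})c$, and the others contribute at most $1.06c$. One
then uses $p'\ge0.963p$, $c'\ge0.965c$, and the minimum of $\varrho$ over
$\delta\in\{1,5/4\}$.

With $v=m-1/2$, define
\[
U_k=\frac12\int\big(\|v+k\theta/2\|^2+\|v-k\theta/2\|^2\big)f(m)^2dm .
\]
Then $\int\|m-m_k\|^2|F_k|\le U_k$. Also $U_0\le b_0/8$, and $U_1\le b_1/4$
because $1-|\cos\pi u|\ge4\|u\|^2$. Since $\|u\|^2-u^2$ is concave,
$U_k-k^2\theta^2/4$ is nonincreasing in $k$. As $p'/c'\le1.63$, \eqref{apriori}
and \eqref{power} yield
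\begin{equation}\label{loc}
U_k\le\frac\theta2+\frac{(k^2-1)\theta^2}4\quad(k\ge1),\qquad
\Big|(-1)^k\int F_k\cos\pi km-1\Big|\le4.8k^2\theta .
\end{equation}

\emph{Step 3: the coefficients.} The function $R_k$ is even about $m_k$, and
$R_k(m+1)=(-1)^kR_k(m)$. Let $m=m_k+v$ with $0\le v\le1/2$, and put
$e=G_k(m)-m_k$. Then $0\le e\le\min(Lv,1/2)$, where $L\le2.05$. Pair the indices
$j=m_k\pm i$. This gives $R_k=b^{k^2}\sum_{i\ge0}\pm q_{k,i}$, where
\[
q_{k,i}(v)=\sum_\pm w(\pm i-v)\Big(1+\frac{1-\cos\alpha k(\pm i-e)}\chi\Big).
\]
For $i=0$ there is only one term, and for $k=2$ all signs are positive.

Let $X_i=e^{-2\beta v^2}\cosh4\beta iv$ and $Y_i=e^{-2\beta v^2}\sinh4\beta iv$.
Expand the cosine. Since $ki$ is an integer,
$\alpha\sin\alpha\le2(1-\cos\alpha)$ and $\alpha^2\le\frac{\pi^2}2(1-\cos\alpha)$,
we get, for any real number $C$,
\begin{equation}\label{pair}
|q_{k,i}(v)-Cq_{k,i}(0)|\le2w(i)\big[(1+\iota k^2i^2)|X_i-C|+
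\iota k^2(2.47L^2v^2X_i+2iLvY_i)\big].
\end{equation}
The right side is halved when $i=0$. For $i\ge1$ we use the elementary bounds
\[
1\le X_i\le X_i(\tfrac12),\qquad X_i-1\le4v^2X_i(\tfrac12),\qquad
Y_i\le2vX_i(\tfrac12).
\]
We measure the contributions to $2R_k$ in units of $r^{k^2/4}h_-$. As
$h_-\ge2w(1/2)$, the prefactor $2w(i)$ then becomes at most
$2P^{k^2/4+i^2-1/4}$.

For $k\ge3$ take $C=\cos\pi kv$. The pairs $(3,0)$ and $(3,1)$ together
contribute at most $v^2$ times
\[
11.2L^2P+(18+18L+11.2L^2)(1+P^2)P^{5/4}+445P^2\le30P^{3/4}.
\]
This is an inequality in $\beta$ alone, and it is tightest at $\beta=1.507$. All
other pairs with $k\ge3$ add less than $P^{3/4}v^2$. Thus
\begin{equation}\label{tails}
\sum_{k\ge3}\sup_v\frac{2|R_k(m_k+v)-R_k(m_k)\cos\pi kv|}{r^{k^2/4}h_-v^2}
\le31P^{3/4}.
\end{equation}
In the same units, the numbers $\hat R_k=2|R_k(m_k)|/(r^{k^2/4}h_-)$ satisfy
\begin{equation}\label{centres}
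\sum_{k\ge3}k^2\hat R_k\le93.5P^2,\qquad
\sum_{k\ge3}\Big(\frac{k^2}4-1\Big)\hat R_k\le13.2P^2 .
\end{equation}

For $k=2$ only an upper bound is needed. Consider first $i=1/2$. With weights
proportional to $w(\pm\frac12-v)$, the variable $\pm1-2e$ has mean square
$1+4e^2-4e\tanh2\beta v$. This is at most $1$, because $e\le\tanh2\beta v$. By
\eqref{jensen},
\[
q_{2,1/2}(v)\le(1+\iota)\big(w(\tfrac12-v)+w(\tfrac12+v)\big),
\]
with equality at $v=0$. Now $2b^4(1+\iota)\le r(1+P^2)$, and the other pairs in
the series for $h$ increase with $v$. So this pair adds at most
$r(h(m)-h_-)+0.3P^{3/4}rh_-v^2$ to $2R_2(m)-2R_2(1/2)$.

For $i=3/2$ and $v\ge1/4$, the same use of \eqref{jensen} bounds the
contribution by $9P^2X_{3/2}\le18.1P^{3/4}v^2$. For $v\le1/4$ the last bound
follows from \eqref{pair} with $C=1$. The pairs with $i\ge5/2$ add less than
$0.1P^{3/4}v^2$. Altogether,
\begin{equation}\label{second}
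0\le2R_2(m)\le2R_2(\tfrac12)+r\big(h(m)-h_-\big)+19P^{3/4}rh_-\|m-\tfrac12\|^2 .
\end{equation}

\emph{Step 4: conclusion.} The Fourier series of $h$ gives
\[
\int(h-h_-)|F_2|\le\int(h-h_-)f^2+4.16p\sin^2\pi\theta .
\]
In $\Gamma$, bound the term $k=2$ by \eqref{second}, and the terms $k\ge3$ by
\eqref{loc}, \eqref{tails} and \eqref{centres}. The central values add up to
$2\sum_{k\ge2}s_kR_k(m_k)$. By \eqref{cancel}, \eqref{centres} and
$\log(1/r)\le4\pi y\theta$, this differs from $-rh_-$ by at most
$170yP^2\theta\,rh_-$. Discarding the nonnegative term $(1-r)\int(h-h_-)f^2$, we
obtain
\begin{gather}
\Gamma\ge h_-\big(1-r(1+\mathcal E)\big)-4.16\,rp\sin^2\pi\theta,\label{Gam}\\
\frac{\mathcal E}\theta=P^{3/4}\Big(19\big(\tfrac12+\tfrac34\theta\big)+
31r^{5/4}\big(\tfrac12+2\theta\big)\Big)+P^2\big(450r^{5/4}+170y\big).\notag
\end{gather}
The last expression decreases in $y$. At $y=0.6$ it is at most $1.8+1.6\theta$;
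its values at $\theta=0,\ .1,\ .2,\ .25$ are at most $1.78,\ 1.82,\ 1.99,\ 2.13$.
At $y=0.85$ it is at most $0.7$. Hence $1+\mathcal E\le e^{k_0\theta}$, with
$k_0=1.8$ for $y\le0.85$ and $k_0=0.7$ for $y>0.85$.

Let $\vartheta(s)=\sum_l(-1)^le^{-\pi sl^2/(2y)}$ and $N=\vartheta-\Theta$. Then
$h_-=\vartheta(\delta)$ and $N(1)=\vartheta(1)$. The terms of $N$ with odd $k$ are
positive exponentials in $s$. The terms with even $k$ add up to $e^{-2\pi ys}$
times a positive increasing function of $s$. Jensen's inequality gives
\[
N(1+2\theta)\ge\vartheta(1)e^{-2\nu\theta},\qquad \nu=1.13+y,
\]
because the mean of the exponents at $s=1$ is at most $\nu$. (It is below
$1.728,\ 1.87,\ 2.12$ at $y=.6,\ .8,\ 1$.)

Put $\zeta=2e^{-\pi/(2y)}/\vartheta(1)$ and $E=e^{-\pi\theta/(2y)}$. The
alternating series for $\vartheta'$ gives
\[
\vartheta(1+2\theta)-\vartheta(\delta)\le\vartheta(1)\zeta E(1-E),\qquad
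\vartheta(\delta)\le\vartheta(1)\big(1+\zeta(1-E)\big).
\]
Moreover $r\le e^{-3.6\pi y\theta}$ and $1-E+2.08E\sin^2\pi\theta\le4.2\theta$.
The latter is affine in $E$, so it only has to be checked for $y=0.6$ and $y=1$.
By \eqref{Gam}, inequality \eqref{goal} now follows from
\[
2\zeta\sinh\Big(\frac{\pi\theta}{4y}\Big)e^{(2\nu-3\pi/(4y))_+\theta}+
e^{(2\nu+4.2\zeta+k_0-3.6\pi y)\theta}<1 .
\]
The left side is convex in $\theta$ and equals $1$ at $\theta=0$. At $\theta=1/4$
it is below $0.94$ for all $y$. Indeed, its values at
$y=.6,\ .7,\ .8,\ .85,\ .9,\ 1$ are at most $.932,\ .89,\ .89,\ .91,\ .80,\ .89$.
This proves Proposition \ref{shear}(a). \epf

\subsection{The upper bound}
Let $0\le\theta\le0.3$ and $0.657\le y\le1$, so that $\beta\ge1.587$ and
$P\le0.042$. Here we choose a gauge adapted to the signs of the extremal vector.

Take a fibre $\xi+\delta\Z$ on which no midpoint is an integer, and compress $H$
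to a finite interval of it. Let $f=\psi$ be a real unit eigenvector for the
largest eigenvalue $\lambda$. We can make $\lambda$ arbitrarily close to
$B(\frac12+iy)$.

Assign a sign to each entry of $\psi$, arbitrarily at the zeros. At each
midpoint $m$, let $G(m)$ be that one of the two nearest integers for which
$(-1)^{G(m)}$ is the product of the two adjacent signs. Then
$F_k=(-1)^{kG_k}|F_k|$, and \eqref{Delta} reads
\[
\Delta=2\sum_{k\ge1}b^{k^2}\sum_m|F_k|\sum_j(-1)^{n+1}w(j-m)(1-\cos n\alpha),
\qquad n=k(j-G_k)\in\Z .
\]
Terms with odd $n$ are nonnegative, and we keep only those with $k=1$ and
$n=\pm1$. For even $n$ we use $1-\cos n\alpha\le n^2(1-\cos\alpha)$. Put
\[
g_0=2Pb\,w(0)(1-4.1P^2),\qquad h_*=h_1(0),\qquad
\eta=\frac{h_+}{h_*}\sum_{k\ge2}b^{k^2},
\]
\[
a_0=\frac{\lambda-h_+}{2h_*}-\eta,\qquad a_1=\frac{2p}{h_*} .
\]
We measure $\Delta$ in units of $2g_0(1-\cos\alpha)$.

\medskip\emph{Step 1: the first band.} The two triple products for $h_1$ show
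that $h_1(m)$ has the sign of $\cos\pi m$, and that
\begin{equation}\label{h1}
(1-4p^2)|\cos\pi m|\le\frac{|h_1(m)|}{h_*}\le
e^{-2\beta\|m\|^2}\,\frac{1-2PC+P^2}{(1-P)^2},\qquad C=\cosh4\beta\|m\| .
\end{equation}
Consider $b\big(w(1-u)+w(1+u)-\sum_{n\ \mathrm{even}}n^2w(n-u)\big)$, where
$u=m-G(m)$. If $G(m)$ is the nearest integer, this is at least
$2PCb\,w(u)(1-4.1P^2)$. Otherwise it is at least $b\,w(\|m\|)(1-4.1P)$. By
\eqref{h1}, in both cases it is at least $g_0C|h_1|/h_*$.

Fix $Q\le8\beta^2$ and put $\phi=1+Q(\|v\|-\theta/2)_+^2$ at the site $v+1/2$. The
mean of $\phi$ over the two ends of a bond is at most $1+Q\|m\|^2\le C$. So the
first band contributes at least $\langle\phi\psi,H_1\psi\rangle/(2h_*)$, where
$H_1$ is the nearest neighbour part of $H$. We now use the eigenvalue equation,
the bound $h_+-h\ge4p\cos^2\pi v$, and $\phi''\le2Q$. They show that this
contribution is at least
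\begin{equation}\label{gain}
\min_v\ \phi(v)\,(a_0+a_1\cos^2\pi v)-2.02Q\theta^2\eta ,
\end{equation}
provided $a_0\geq0$, which holds by Step 4.

\emph{Step 2: the bands $k\ge3$.} For $k=3$ we may assume $0<m\le1/2$. Then
$3G_3\in\{-1,0,1,2,3\}$, and the value $-1$ requires $m<\theta$. In each of the
five cases, $\sum_{n\ \mathrm{even}}n^2w(j-m)\le4.1w(0)$. For $k\ge4$ use
$|n|\le k(|j-m|+1)$. The total loss from these bands is at most $2.1b^8/P$.

\emph{Step 3: the second band.} A loss occurs only at sites $m$ where $G_2$ is an
integer. There $F_2\ge0$. Also $G(m+\delta/2)-G(m-\delta/2)\in\{0,2\}$, which
gives $u:=|m-G_2|\le\delta/2$. The loss at such a site is at most $\ell(u)F_2$,
where
\[
\ell(u)=\frac{4b^4}{g_0}\sum_jj^2w(j-u).
\]
The function $\ell$ increases on $[0,\delta/2]$, and on $[0,1/2]$ it is a convex
function of $\sin^2\pi u$. To see the latter, note that $\ell'(u)/\sin2\pi u$ is a
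positive combination of the products
\[
\frac{ue^{-2\beta u^2}}{\sin2\pi u}\cdot
\Big(\frac{j\sinh4\beta ju}u-\cosh4\beta ju\Big),\qquad j\ge1 .
\]
The first factor increases because $\beta<\pi^2/3$. The second is positive, and
it increases because $\coth4\beta u-1/(4\beta u)\ge u$. Consequently, for any
numbers $\ell_0\ge\ell(\theta/2)$ and $\ell_1\ge\ell(\delta/2)/\cos\pi\theta$ with
$\ell_1\ge\ell_0$,
\[
\ell(u)\le\ell_0+(\ell_1-\ell_0)\big(\sin^2\pi u-\sin^2\tfrac{\pi\theta}2\big)_+ .
\]
Let $h^\pm=h_1(m\pm\delta/2)$. The difference of squared sines equals
$-\cos\pi(m-\frac\delta2)\cos\pi(m+\frac\delta2)$. So \eqref{h1} gives
\begin{equation}\label{profile}
\ell(u)\le\ell_0+\mu\,\frac{(-h^-h^+)_+}{h_*^2},\qquad
\mu=\frac{\ell_1-\ell_0}{(1-4p^2)^2}.
\end{equation}

The last term is controlled by a substitute for the Perron-Frobenius theorem.
Let $\psi^-$ and $\psi^+$ be the parts of $\psi$ to the left and to the right of
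a site $m$ of the interval. The quadratic form of $\lambda-H$ vanishes at
$\psi$. It is nonnegative at $\psi^--\psi^+$, whatever value is inserted at $m$.
Minimizing over that value in both cases and subtracting, we find
\[
(H\psi^-)(m)\,(H\psi^+)(m)+\big(\lambda-h(m)\big)\langle H\psi^-,\psi^+\rangle\ge0 .
\]
Write $(H\psi^\pm)(m)=h^\pm\psi(m\pm\delta)+e^\pm(m)$. Then
$\|e^\pm\|_{\ell^2}\le\eta h_*$ and
$\sum_m|\langle H\psi^-,\psi^+\rangle|\le1.006\,\eta h_*$. By the Cauchy-Schwarz
inequality,
\begin{align*}
\sum_{F_2\ge0}\frac{(-h^-h^+)_+}{h_*^2}F_2
&\le1.006\,\eta\,\frac{\lambda-h_-}{h_*}+2\eta+\eta^2\\
&\le2\eta\big(1+1.51\eta+1.01(a_0+a_1)\big).
\end{align*}

\emph{Step 4: conclusion.} Combining the three steps, $\Delta>0$ follows from
\begin{equation}\label{final}
\min_v\ \phi(v)\,(a_0+a_1\cos^2\pi v)-C_0-C_1(a_0+a_1)>0,
\end{equation}
where
\[
C_0=\ell_0+2.1\frac{b^8}P+2.02Q\theta^2\eta+2\mu\eta(1+1.51\eta),\qquad
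C_1=2.02\mu\eta .
\]
We have $h_*=2c(1+p^2+p^6+\cdots)$. So Lemma \ref{L2}, with $\sigma\le1$, gives
$a_0\ge u_0-u_1a_1$, where
\[
u_0=\frac{4J_1(z)-6.1p^2z-2.4c^3}{4(1+p^2+p^6+\cdots)}-\eta,\qquad
u_1=\frac{2-2J_0(2z)+8.1p^3z^2}4 .
\]
Since $C_1<1$, we may replace $a_0$ by $u_0-u_1a_1$ in \eqref{final}. The left
side then becomes a concave function of $a_1$.

Divide the parameter range into the eight rectangles below. The quantities
$\eta$, $\ell(\theta/2)$, $b^8/P$ and $c$ decrease in both $\theta$ and $y$. The
quantity $p$ decreases in $\theta$ and increases in $y$, while $\theta^2\eta$ does
the opposite. So each of them is bounded by its value at a corner. In $\phi$ we
use the largest $\theta$ of the rectangle. Since
$\ell(\delta/2)=2e^{-2\pi y\theta}\big(1+e^{-4\beta\delta}+4P^{2-\theta}+\cdots\big)
/(1-4.1P^2)$, we can take $\ell_1=2.01$ for $\theta\le0.1$ and $\ell_1=1.41$ for
$\theta\ge0.1$.

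The last column is a lower bound for the left side of \eqref{final} at both
endpoints of the range of $a_1$.
{\footnotesize
\[
\begin{array}{cc|ccccccccc}
\theta&y&z&Q&u_0&u_1&a_1&\ell_0&C_0&C_1&\\ \hline
{[0,.1]}&[.657,.72]&1&28&.362&.391&[.43,.60]&.182&.449&.199&.03\\
&[.72,.82]&.6&33&.222&.167&[.56,.85]&.135&.343&.160&.09\\
&[.82,.9]&.4&43&.147&.079&[.83,1.10]&.085&.222&.109&.20\\
&[.9,1]&.3&52&.106&.046&[1.07,1.50]&.058&.162&.085&.12\\ \hline
{[.1,.3]}&[.657,.72]&1&20&.384&.390&[.37,.57]&.142&.335&.101&.07\\
&[.72,.82]&.6&24&.241&.166&[.51,.84]&.104&.250&.077&.05\\
&[.82,.9]&.4&31&.162&.078&[.81,1.14]&.064&.157&.049&.11\\
&[.9,1]&.3&37&.118&.046&[1.09,1.64]&.043&.110&.035&.06
\end{array}
\]}
All entries of the last column are positive. This proves Proposition
\ref{shear}(b), and completes the proof of the Theorem. \epf

\section{Further questions}

\begin{enumerate}
\item Is the hexagonal lattice optimal for $A_\Lambda$ and $B_\Lambda$ among all
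uniformly discrete sets of uniform density $\delta$? Our argument uses the
lattice structure throughout.

\item The recovery results of \cite{DL,AS} rest on $L^1$ estimates. Does the
Theorem hold for the sampling constants of the modulation space $M^1$?

\item Are $A(x+iy)$ and $B(x+iy)$ monotone in $x\in[0,1/2]$ for every
$y\ge1/2$? Proposition \ref{shear} only compares with the endpoint, and only in
a strip.
\end{enumerate}

\end{document}
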